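# Determinization of Min-Plus Automata is in EXPSPACE

Claude

*Autonomous unpublished manuscript*

**Abstract.** A min-plus (tropical) automaton is a nondeterministic finite automaton with integer weights. It maps a word to the least weight of an accepting run on it. Some of these automata have no deterministic equivalent. Whether a given automaton has one was only recently shown to be decidable, and the best known upper bound is primitive recursive.

We show that the problem is in EXPSPACE, and that every determinizable min-plus automaton has a deterministic equivalent of doubly-exponential size. The same bounds hold for unambiguous equivalents. The proof does not rely on the earlier decidability results.

## 1 Introduction

Weighted automata refine the yes/no answer of a finite automaton into a number, such as a cost or a delay. In *min-plus automata* (WFAs, for short), weights are added along a run, and nondeterminism is resolved by taking the cheapest run.

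Nondeterminism makes WFAs both more expressive and harder to analyze. For instance, their equivalence problem is undecidable [12], although it is easy for deterministic WFAs. This motivates the *determinization problem*: does a given WFA have a deterministic equivalent?

The problem was open for decades [14], until Almagor, Arbel and Sheinvald proved it decidable [1]. They later obtained a primitive-recursive upper bound [2], and they reduced the existence of an unambiguous equivalent to determinization [3]. To our knowledge, no elementary bound was known for either problem.

We show that both problems are in EXPSPACE. Moreover, suppose that a WFA has $n$ states and weights of absolute value at most $W$. If it has a deterministic (or unambiguous) equivalent, then it has one with $(W+1)^{2^{O(n^4)}}$ states.

**Example 1.** Consider a WFA over $\{a,b\}$ with two states $p,q$, both initial and accepting. State $p$ has loops of weight 1 on $a$ and 0 on $b$. State $q$ has loops of weight 0 on $a$ and 1 on $b$. The words $a^k$ and $b^k$ have value 0, but $a^kb^k$ has value $k$. Thus a run can fall $k$ behind and still end up optimal. No deterministic WFA can keep track of such *gaps* for all $k$.

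Now allow a switch between $p$ and $q$, on any letter, at cost $c\ge1$. The best runs to $p$ and to $q$ then never differ by more than $c$, and the WFA is determinizable.

In general, a switch is not a single transition. Its cost may be accumulated by other runs over a long factor, and those runs have gaps of their own. We must show that this nesting cannot create gaps that are bounded and yet enormous. ∎

We take our plan from Almagor and Dafni's work on discounted-sum automata [4]. They compute a threshold above which a gap can be pumped to infinity, and they justify the pumping by separating the states into layers that the pumped runs cannot mix. Their argument uses discounting, under which a large gap keeps growing. Without discounting, a large gap can close again. We therefore separate runs by the cost of *exchanging* them, rather than by their weights, and use induction on the number of separated runs.

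*Related Work.* Before [1], determinizability was known to be decidable for unambiguous WFAs [15] (following [6]), finitely ambiguous WFAs [11] and polynomially ambiguous WFAs [10]. The connection between bounded gaps and a pruned subset construction is standard [5, 8, 1, 3]. We prove the version we need in Section 5.

Section 6 builds on the theory of distance automata [9], in particular on Leung's topological closure and stabilization [13] and on Simon's factorization forests [16, 17]. Our limit blocks express nested pumping, as do the cactus letters of [1]. Our notion of width is an approximate, pairwise variant of tropical rank [7]. The main new arguments are Lemma 6 and Section 7. The proof of Lemma 5, which adapts known techniques, is in the appendix.

## 2 Preliminaries

A WFA $\mathcal A$ consists of an alphabet $\Sigma$, a set $Q$ of $n$ states, initial states $Q_0$, accepting states $F$, weighted transitions, and a final weight for each accepting state. Weights are integers in $[-W,W]$, with $W\ge1$, written in binary. The value $\mathcal A(w)$ is the least weight of an accepting run on $w$, including the final weight, or $\infty$ if there is no such run. Two WFAs are *equivalent* if they give every word the same value.

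A WFA is *deterministic* if it has one initial state and at most one transition per state and letter. It is *unambiguous* if every word has at most one accepting run. We fix $\mathcal A$ and assume, without loss of generality, that each of its states lies on an accepting run.

All matrices are indexed by $Q\times Q$, have entries in $\mathbb Z\cup\{\infty\}$, and are multiplied by
$$(XY)(p,q)=\min_c\,\big(X(p,c)+Y(c,q)\big).$$
The *norm* $\|X\|$ is the least entry of $X$, so $\|XY\|\ge\|X\|+\|Y\|$. A *shift* adds the same integer to all entries. For a word $u$, the entry $M_u(p,q)$ is the least weight of a run from $p$ to $q$ on $u$.

## 3 Gaps and Separation of Runs

Let $T(x)$ be the set of states reachable from $Q_0$ on $x$, and let $U(y)$ be the set of states from which $y$ is accepted. A *context* is a pair $(T(x),U(y))$ such that $xy$ is accepted. There are at most $4^n$ contexts.

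For every accepted word $xay$ with $a\in\Sigma$, the *context graph* has an $a$-labelled edge from $(T(x),U(ay))$ to $(T(xa),U(y))$. A path labelled $u$ from $(T(x),\cdot)$ to $(\cdot,U(y))$ exists exactly when $xuy$ is accepted. The *matrix of this path* is $M_u$, with all entries outside rows $T(x)$ and columns $U(y)$ replaced by $\infty$. It has a finite entry, and concatenating paths multiplies their matrices.

A *block* is a matrix with a finite entry, together with a source context and a target context. A *chain* is a sequence $X_1,\dots,X_k$ of blocks with matching contexts whose product has a finite entry. Block $X_t$ lies between *times* $t-1$ and $t$. For an interval $I$ of indices, $X_I$ is the corresponding product. The empty product has norm 0.

A *run* $\rho$ on $I$ chooses a state at each time so that the entries it uses are finite. Their sum is $\mathrm{wt}_I(\rho)$. The run is a *geodesic* if it is a cheapest run between its endpoints. Every finite entry of $X_I$ is attained by a geodesic, and every restriction of a geodesic is a geodesic.

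**Definition 1 (Gap).** The *gap* of a chain is the maximum of
$$\|X_{I\cup J}\|-\|X_I\|-\|X_J\|$$
over adjacent intervals $I,J$. We write $\mathrm{gap}(\mathcal A)$ for the supremum of the gaps of the chains formed by the edges of paths in the context graph.

A run $\rho$ is *$H$-low* on $I$ if $\mathrm{wt}_J(\rho)\le\|X_J\|+H$ for every subinterval $J\subseteq I$. In that case, the chain restricted to $I$ has gap at most $2H$.

**Definition 2 (Separation).** Let $K\ge0$. Two finite entries $(p,q)$ and $(p',q')$ of $X$ are *$K$-linked* if
$$X(p,q')+X(p',q)\le X(p,q)+X(p',q')+K,$$
and *$K$-separated* otherwise. The *$K$-width* of $X$ is the largest number of pairwise $K$-separated finite entries. Two geodesics are $K$-linked (or $K$-separated) on $I$ if the entries of $X_I$ given by their endpoints are.

Thus linked runs can exchange their endings at a total extra cost of at most $K$. Entries in the same row are 0-linked, so the width of a block lies between 1 and $n$. None of these notions changes when blocks are shifted.

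Suppose that $\|X_t\|=0$ and that the entry $(p,q)$ of $X_t$ is $K$-linked with the entry used by $\rho$. Since all entries are nonnegative,
$$X_t(\rho(t-1),q),\ \ X_t(p,\rho(t))\ \le\ X_t(p,q)+\mathrm{wt}_t(\rho)+K. \tag{1}$$

**Lemma 1.** *Let $I$ be an interval of a chain.*

1. *If two geodesics on $I$ are $K$-linked on a subinterval, then they are $K$-linked on $I$.*
2. *Let $\pi,\rho,\sigma$ be geodesics on $I$, and let $t_1<t_2<t_3$ be in $I$. If $\sigma$ is $K$-linked with $\pi$ on blocks $t_1$ and $t_3$, and with $\rho$ on block $t_2$, then $\pi$ and $\rho$ are $3K$-linked on $I$.*
3. *Suppose that all blocks have norm 0. Let $\rho$ be a geodesic and $\sigma$ any run on $I$, and suppose that they are $K$-linked on the first and last blocks of $I$. If $I^\circ$ is $I$ without these blocks, then $\mathrm{wt}_{I^\circ}(\rho)\le\mathrm{wt}_I(\sigma)+2K$.*

*Proof.* For item 1, perform the exchange inside the subinterval.

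For item 2, perform all three exchanges, at a total extra cost of at most $3K$. This gives three runs:

- one follows $\pi$, then $\sigma$, then $\rho$;
- one follows $\rho$, then $\sigma$, then $\pi$;
- one follows $\sigma$, then $\pi$, then $\sigma$.

The third has the endpoints of $\sigma$, so it weighs at least $\mathrm{wt}_I(\sigma)$. Hence the first two weigh at most $\mathrm{wt}_I(\pi)+\mathrm{wt}_I(\rho)+3K$ in total.

For item 3, we may assume that $I$ has at least two blocks. Consider the run that crosses from $\rho$ to $\sigma$ in the first block and back in the last. By (1), it weighs at most $\mathrm{wt}_I(\sigma)+\mathrm{wt}_I(\rho)-\mathrm{wt}_{I^\circ}(\rho)+2K$. Since $\rho$ is a geodesic, it weighs at least $\mathrm{wt}_I(\rho)$. ∎

## 4 Determinization is in EXPSPACE – Proof Overview

Section 5 shows that $\mathrm{gap}(\mathcal A)$ is finite when $\mathcal A$ is determinizable, and that a bound on it gives a bound on the size of a deterministic equivalent. It then remains to prove that *if $\mathrm{gap}(\mathcal A)$ is finite, it is at most doubly exponential*.

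We use finiteness only qualitatively. In Section 6 we close the blocks under limits, which amounts to allowing nested pumping. Finiteness of $\mathrm{gap}(\mathcal A)$ implies that a product of limit blocks always has a finite entry. A block has a small *grade* if its large entries can be pumped to infinity while its small entries are preserved. Two blocks of small grade have a small gap, since some run survives the pumping of both. So we aim to bound the grade of the matrix of every path.

Section 7 does this by induction on width. Suppose that all blocks of a chain have width at most $r$. We cut the chain into minimal factors of width less than $r$, measured with a much larger margin, and use these factors as the blocks of the next round. Just before a factor is completed, $r$ strongly separated geodesics cross it. We analyze such factors by a second induction, on how many of these geodesics are low.

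The key step is Lemma 7. It gives a bound on the grade that assumes certain geodesics are $H$-low, but *does not depend on $H$*. We can therefore fix the grades first and the thresholds $H$ afterwards, which avoids circularity. The two inductions have $O(n^2)$ steps in total, and each step raises our bound to a singly-exponential power.

## 5 Small Gaps Imply Small Equivalent Automata

**Lemma 2.** *If $\mathcal A$ has an unambiguous equivalent, then $\mathrm{gap}(\mathcal A)<\infty$.*

*Proof.* Let $\mathcal B$ be an unambiguous equivalent. Consider two consecutive paths labelled $u,v$, with matrices $X,Y$, leading from $(T(x),\cdot)$ to $(\cdot,U(y))$. We can take $x,y$ from a fixed finite set of words.

Let $s$ be the state reached after $xu$ by the accepting run of $\mathcal B$ on $xuvy$. Choose $x'$ with $T(x')=T(xu)$ on which $\mathcal B$ can reach $s$. Choose $y'$ with $U(y')=U(vy)$ that $\mathcal B$ accepts from $s$. These words can also be taken from a fixed finite set. By unambiguity,
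$$\mathcal A(xuvy)+\mathcal A(x'y')=\mathcal A(xuy')+\mathcal A(x'vy).$$
Up to errors bounded independently of the paths, the four terms are $\|XY\|$, $0$, $\|X\|$ and $\|Y\|$, respectively. ∎

For $b\in\mathbb N$, let $\mathcal D_b$ be the following deterministic WFA. Its states are the vectors $v\in\{0,\dots,b,\infty\}^Q$ with least entry 0. The initial vector is 0 on $Q_0$ and $\infty$ elsewhere. On a letter $a$, it computes $vM_a$ and outputs the least entry as the transition weight, provided that this entry is finite. It then subtracts this weight from all entries and replaces those above $b$ by $\infty$. The final weight of $v$ is the minimum, over $q\in F$, of $v(q)$ plus the final weight of $q$. The state $v$ is accepting if this minimum is finite.

The WFA $\mathcal U_b$ is defined in the same way, except that its state also contains a set $U\subseteq Q$. The initial set is guessed among those that meet $Q_0$. On a letter $a$, the set may change from $U$ to $U'$ if $U$ is exactly the set of states with an $a$-transition into $U'$. Entries outside the current set are replaced by $\infty$ before the least entry is taken. Accepting states have $U=F$.

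If $xy$ is accepted by $\mathcal A$, then $\mathcal U_b$ has exactly one run on $x$ that ends with the set $U(y)$. In particular, $\mathcal U_b$ is unambiguous. Its transition weights lie in $[-W,W]$, because a state with entry 0 always has a successor in $U'$. Both constructions track actual runs of $\mathcal A$, so $\mathcal D_b\ge\mathcal A$ and $\mathcal U_b\ge\mathcal A$ pointwise.

**Lemma 3.** *Let $\mathrm{gap}(\mathcal A)\le C$, and put $b=C+2W$ and $b'=b+2W\cdot4^n(b+2)^{2n}$. Then $\mathcal U_b$ is equivalent to $\mathcal A$. If $\mathcal A$ is determinizable, then so is $\mathcal D_{b'}$ equivalent to $\mathcal A$.*

*Proof.* For a context $(T(x),U)$, let $m(x,U)$ be the least weight of a run on $x$ from $Q_0$ to $U$. This is the norm of a path in the context graph.

Consider a run on $x$ from $Q_0$ to $U$ of weight at most $m(x,U)+2W$. Each suffix of this run weighs at least the norm of the corresponding suffix of the path. By the gap bound, each prefix of the run therefore weighs at most $b$ more than the norm of the corresponding prefix of the path. Hence $\mathcal U_b$ never discards this run. It follows that the run of $\mathcal U_b$ on $x$ ending with $U$ has weight $m(x,U)$, and that $\mathcal U_b$ is equivalent to $\mathcal A$.

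Now let $\mathcal D$ be a deterministic equivalent of $\mathcal A$. Fixing one word $y$ for each set $U(y)$ shows that $m(x,U)$ is within a constant of the weight of the run of $\mathcal D$ on $x$. Thus $m(x,U)-m(x,U')$ is bounded, over all $x$ and all contexts $(T(x),U)$ and $(T(x),U')$.

Consider the two runs of $\mathcal U_b$ on $x$ that end with $U$ and $U'$. They have equal weights on every simultaneous cycle, since otherwise pumping would make their difference unbounded. As $\mathcal U_b$ has at most $2^n(b+2)^n$ states, removing such cycles gives
$$|m(x,U)-m(x,U')|\le b'-b.$$

Every state of $T(x)$ belongs to some set $U(y)$. Hence each prefix of an optimal accepting run of $\mathcal A$ weighs at most $b'$ more than the cheapest run on that prefix. So $\mathcal D_{b'}$ never discards it. ∎

## 6 Pumping Large Entries to Infinity

**Throughout Sections 6 and 7 we assume that $\mathrm{gap}(\mathcal A)<\infty$.**

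### 6.1 Limit Blocks and Grades

A sequence of blocks with the same contexts *converges* to a block if it converges entrywise in $\mathbb Z\cup\{\infty\}$. Let $\mathcal L$ be the set of all limits of shifted matrices of nonempty paths in the context graph.

**Lemma 4.** *The set $\mathcal L$ is closed under shifts and limits. Every sequence of norm-0 blocks in $\mathcal L$ with the same contexts has a convergent subsequence. If $X,Y\in\mathcal L$ have matching contexts, then $XY$ has a finite entry and belongs to $\mathcal L$.*

*Proof.* Closure under shifts is immediate, and closure under limits follows by a diagonal argument. The second claim holds because $\mathbb N\cup\{\infty\}$ is compact and some position holds a 0 infinitely often.

For the third claim, let shifted path matrices $X_m$ and $Y_m$ converge to $X$ and $Y$. Then $X_mY_m$ converges entrywise to $XY$. Eventually $\|X_mY_m\|\le\|X\|+\|Y\|+\mathrm{gap}(\mathcal A)$, so $XY$ has a finite entry. ∎

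From now on, all blocks are in $\mathcal L$.

**Definition 3 (Approximant).** A *$(K,L)$-approximant* of $X$ is a block $Y\in\mathcal L$ with the same contexts such that:

1. $X(p,q)=Y(p,q)$ whenever one of the two is at most $\|X\|+K$;
2. if $Y(p,q)$ is finite, then $X(p,q)\le\|X\|+L$.

We call $K$ the *precision*.

We fix the constants
$$h=12\cdot9^{n^2},\qquad d=3n^2h+1,\qquad i^*=5n(n+1)+1,\qquad D=(i^*+1)d,$$
$$B_0=2W+(8n)^{n+3},\qquad B_{i+1}=B_i^{\,3D}.$$

**Definition 4 (Grade).** For $0\le i\le i^*$, a block *has grade $i$* if it has a $\big(K,(K+B_i)^{(i+1)d}\big)$-approximant for every $K\in\mathbb N$.

When we take an approximant of a graded block, we mean one provided by this definition. The exponent $(i+1)d$ is always at most $D$. Grades are invariant under shifts, and a block of grade $i<i^*$ also has grade $i+1$. The matrix of an edge has grade 0, since it is its own $(K,2W)$-approximant.

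### 6.2 A Small Gap Implies a Small Grade

For matrices over $\mathbb N\cup\{\infty\}$, say that $Y$ *$N$-covers* $X$ if, for all $p,q$,
$$Y(p,q)<\infty\ \Rightarrow\ X(p,q)\le N\qquad\text{and}\qquad Y(p,q)=0\ \Rightarrow\ X(p,q)=0.$$

The next lemma is a form of the limitedness theorem for distance automata. The feature we need is that its bound is polynomial in $S$.

**Lemma 5.** *Suppose that $Y_t$ $N$-covers $X_t$ for $1\le t\le k$. Let $c_0,\dots,c_k$ be colours from a set of size at most $S$, where $S\ge2$. Let $\Gamma$ be the graph with an edge from $c_{t-1}$ to $c_t$ carrying $Y_t$, for each $t$. Then some entrywise limit of products along nonempty paths of $\Gamma$ from $c_0$ to $c_k$ is an $NS^h$-cover of $X_1\cdots X_k$.*

**Lemma 6.** *Let $X_1,\dots,X_k$ be a chain of blocks of grade $i$, with product $X$.*

1. *$\|X\|\le\sum_t\|X_t\|+kB_i^D$.*
2. *If $i<i^*$ and the chain has gap at most $B_i^{D+1}$, then $X$ has grade $i+1$.*
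3. *If $i<i^*$ and $k\le B_0$, then $X$ has grade $i+1$.*

*Proof.* For item 1, take approximants of precision 0. By Lemma 4, their product has a finite entry. A run attaining it weighs at most $\|X_t\|+B_i^D$ in each $X_t$.

Item 3 follows from items 1 and 2, since by item 1 the gap is at most $kB_i^D$.

For item 2, put $C=B_i^{D+1}$ and fix a precision $K$. We make all weights nonnegative and then apply Lemma 5.

Shift the blocks so that every prefix of the chain has norm 0. Then every interval has norm in $[-C,0]$. Let $\varphi_t(q)$ be the least weight of a run that starts at any time and state, and ends in $q$ at time $t$. The empty run is allowed. Thus $\varphi_0=0$, all values $\varphi_t(q)$ lie in $[-C,0]$, and
$$X'_t(p,q):=\varphi_{t-1}(p)+X_t(p,q)-\varphi_t(q)\ \ge\ 0.$$

Let $Y_t$ be an approximant of $X_t$ of precision $K+3C$, and define $Y'_t$ from $Y_t$ by the same formula. Wherever $X_t$ and $Y_t$ differ, both exceed $K+2C$. So wherever $X'_t$ and $Y'_t$ differ, both exceed $K+C$. In particular, $Y'_t$ is nonnegative and $N$-covers $X'_t$, where
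$$N=(K+3C+B_i)^{(i+1)d}+C.$$

For a nonnegative matrix $Z$, let $[Z]$ be the entrywise minimum of $Z$ and $K+C+1$. Then $[ZZ']$ is determined by $[Z]$ and $[Z']$, and $[X'_t]=[Y'_t]$. Let the colour $c_t$ consist of the context at time $t$, the vector $\varphi_t$, and the matrix $[Y'_1\cdots Y'_t]$. With $\beta=K+B_{i+1}$, the number of colours is at most
$$4^n(C+1)^n(K+C+2)^{n^2}\le\beta^{3n^2}=:S.$$

Let $Y'$ be the limit given by Lemma 5, and let $X'=X'_1\cdots X'_k$. By the third component of the colours, the product $Z$ along any path from $c_0$ to $c_k$ satisfies $[Z]=[X']$. Hence $[Y']=[X']$.

Set $Y(p,q)=Y'(p,q)+\varphi_k(q)$, and note that $X(p,q)=X'(p,q)+\varphi_k(q)$. It follows that $X$ and $Y$ agree wherever one of them is at most $K$. In particular, $Y$ has a finite entry.

Along a path of $\Gamma$, the contexts match and the potentials $\varphi$ cancel. So $Y$ is a limit of products of the blocks $Y_t$, and $Y\in\mathcal L$. Finally, if $Y(p,q)$ is finite, then
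$$X(p,q)\le X'(p,q)\le NS^h\le\beta^{(i+1)d+1+3n^2h}=\beta^{(i+2)d}.$$
Thus $Y$ is the required approximant. ∎

## 7 Bounding the Gaps by Separation

### 7.1 Separated Low Runs Imply a Small Grade

**Lemma 7.** *Let $i+2\le i^*$, $K\le B_i$ and $H\ge B_{i+1}$. Let $X_1,\dots,X_k$ be a chain of blocks of grade $i$. Let $\rho_1,\dots,\rho_s$, with $s\le n$, be geodesics on the whole chain such that:*

- *(a) they are pairwise $H^{3D}$-separated;*
- *(b) each of them is $H$-low;*
- *(c) every entry of every $X_t$ of value at most $\|X_t\|+H^{2D}$ is $K$-linked with the entry used by some $\rho_j$.*

*Then $X=X_1\cdots X_k$ has grade $i+2$.*

*Proof.* Shift all blocks to norm 0. Note that $s\ge1$, by (c). Put
$$N=B_i^D,\quad N'=3N+2K,\quad P=3N'+2K,\quad \kappa=4^nn^{n+1},\quad G=\kappa P,\quad L=H^{2D}.$$
Then $P\le17N\le H$ and $2G\le B_i^{D+1}$. Of these numbers, only $L$ depends on $H$.

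Call an interval *calm* if some $\rho_j$ is $G$-low on it. A calm interval has gap at most $2G$, so its product has grade $i+1$ by Lemma 6(2).

Cut the chain greedily, from left to right, into shortest non-calm intervals and a remainder that is calm or empty. Each of these non-calm intervals is a calm or empty interval followed by one block. If there are fewer than $3n^3$ of them, then $X$ is a product of at most $6n^3\le B_0$ blocks of grade $i+1$. Lemma 6(3) then finishes the proof.

Otherwise, choose $n^2$ disjoint *sections*, each made of $3s$ consecutive non-calm intervals. We will construct a product of limit blocks with no finite entry, contrary to Lemma 4.

*Step 1: ordering the geodesics.* Call an entry of $X_t$ *light* if its value is at most $L$. By (c), we can give each light entry an *index* $j$ such that it is $K$-linked with $\rho_j$.

A section has an *arc* $j\to j'$, for $j\ne j'$, if two of its blocks $X_t,X_{t+1}$ have light entries $(p,q)$ and $(q,q')$ with indices $j$ and $j'$, respectively. By (1) and (b), a run can then cross from $\rho_j$ to $\rho_{j'}$ within these two blocks, through $q$, with weight at most $2(L+H+K)$.

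We claim that the arcs of some section form an acyclic graph. Let $R_m$ be the set of pairs $(j,j')$ such that $j'$ is reachable from $j$ using, in order, at most one arc from each of the first $m$ sections. These sets increase with $m$, and $R_0$ is the identity relation. So $R_m=R_{m-1}$ for some $m\le n^2$. For every arc $j\to j'$ of section $m$, we then have that $(a,j)\in R_m$ implies $(a,j')\in R_m$.

Suppose that section $m$ has a cycle through distinct $j,j'$. Then both $(j,j')$ and $(j',j)$ belong to $R_m$. So there is a run from the start of $\rho_j$ to the end of $\rho_{j'}$ that consists of at most $n^2$ crossings and at most $n^2+1$ segments of the geodesics. By (b) and superadditivity of the norm, it weighs at most
$$\|X\|+(n^2+1)H+2n^2(L+H+K)\le\|X\|+8n^2L.$$
The same holds with $j$ and $j'$ exchanged. Hence $\rho_j$ and $\rho_{j'}$ are $16n^2L$-linked. Since $16n^2L\le H^{3D}$, this contradicts (a).

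From now on we work inside an acyclic section. We renumber the geodesics so that every arc increases the index.

*Step 2: separating the states into layers.* For a block $X_t$ of the section, let the *layer* $\ell_t(q)$ be the largest index of a light entry of $X_t$ that ends in $q$. If there is no such entry, the layer is 1. At the initial time of the section, all layers are 1. Every light entry $(p,q)$ of $X_t$ with index $j$ then satisfies
$$\ell_{t-1}(p)\le j\le\ell_t(q). \tag{2}$$
So layers never decrease along a run of light entries. If such a run starts and ends in layer $j$, then all its entries have index $j$.

Consider an interval of the section from time $t$ to time $t'$. A *replacement* for it is a block $Y\in\mathcal L$ with the same contexts such that every finite entry $(p,q)$ satisfies $\ell_t(p)\le\ell_{t'}(q)$. The replacement *kills layer $j$* if it has no finite entry with $\ell_t(p)=\ell_{t'}(q)=j$.

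An approximant of $X_t$ of precision at most $3H$ is finite only on light entries, because $(3H+B_i)^D\le L$. By (2), products of such approximants are replacements.

*Step 3: killing one layer.* Fix $j$, and consider the $j$-th triple of non-calm intervals of the section. Its middle interval has a subinterval $I$ with
$$\mathrm{wt}_I(\rho_j)>\|X_I\|+G.$$
We show that some subinterval of the triple has a replacement that kills layer $j$. There are two cases.

*Case A: $\mathrm{wt}_t(\rho_j)>N'$ for some $t\in I$.* Multiply approximants of precision 0 of the blocks $X_{t-1},X_t,X_{t+1}$. A finite entry from layer $j$ to layer $j$ would give a run on these three blocks of weight at most $3N$, all of whose entries have index $j$. By Lemma 1(3), this would imply $\mathrm{wt}_t(\rho_j)\le3N+2K=N'$. So the product kills layer $j$.

*Case B: $\mathrm{wt}_t(\rho_j)\le N'$ for all $t\in I$.* Let $\pi$ be a run on $I$ of weight $\|X_I\|$. For $t\in I$, let $I_1$ and $I_2$ be the parts of $I$ before and after $t$. By (b),
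$$\mathrm{wt}_t(\pi)\le\|X_I\|-\|X_{I_1}\|-\|X_{I_2}\|\le\mathrm{wt}_I(\rho_j)-\|X_{I_1}\|-\|X_{I_2}\|\le3H.$$
Let $Y_t$ be an approximant of $X_t$ of precision $3H$. It agrees with $X_t$ on the entry used by $\pi$.

Let $\Delta(t)$ be the weight of $\rho_j$ minus the weight of $\pi$, on the part of $I$ up to time $t$. This quantity starts at 0, ends above $\kappa P$, and increases by at most $N'$ per block. For $m=0,\dots,\kappa$, let $t_m$ be the first time at which $\Delta\ge mP$. Then $\Delta(t_m)<mP+N'$.

Two of these $\kappa+1$ times have the same context, the same state of $\pi$ and the same layer function. The interval $J$ between them satisfies
$$\mathrm{wt}_J(\pi)<\mathrm{wt}_J(\rho_j)-2N'-2K=:\theta.$$

Let $V$ be the product of the $Y_t$ over $J$. We claim that every entry of $V$ from layer $j$ to layer $j$ is at least $\theta$. Take a run attaining such a finite entry. All its entries have index $j$. Call one of them *exceptional* if $X_t$ and $Y_t$ differ on it.

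- An exceptional entry has value above $3H\ge P$ in $Y_t$. So it exceeds the weight of $\rho_j$ on that block by at least $P-N'=2N'+2K$.
- On a maximal segment without exceptional entries, Lemma 1(3) shows that the run is cheaper than $\rho_j$ by at most $2N'+2K$.

The number of such segments is at most one more than the number of exceptional entries, so the claim follows.

The two ends of $J$ have the same context and the same layers, so every power $V^m$ is a replacement for $J$. Its entries from layer $j$ to layer $j$ are at least $m\theta$. On the other hand, $\pi$ is a cycle on $J$, so $\|V^m\|\le m\cdot\mathrm{wt}_J(\pi)$. Shift each $V^m$ to norm 0, and take a limit point using Lemma 4. This is a replacement for $J$ that kills layer $j$.

*Step 4: killing all layers.* For $j=1,\dots,s$, use the replacement from Step 3 inside the $j$-th triple. Replace all other blocks of the section by approximants of precision 0. By induction on $j$, any run through the resulting sequence is in a layer above $j$ after the $j$-th triple. There is no layer above $s$, so the product has no finite entry. This contradicts Lemma 4. ∎

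### 7.2 Constant Width Implies a Small Grade

We now drop the assumption that the separated geodesics are low.

**Lemma 8.** *Let $i'=i+4n+4$ and $i''=i+5n+5$, and assume that $i''\le i^*$. Consider a chain of blocks of grade $i$, each of $B_i$-width at most $r$. If its product has $B_{i''}$-width at least $r$, then the product has grade $i'$.*

*Proof.* Put $K=B_i$. Fix geodesics $\rho_1,\dots,\rho_r$ that are pairwise $B_{i''}$-separated on the whole chain, and call them *strands*. By Lemma 1(1), they are $B_{i''}$-separated on every nonempty subinterval.

Each block has $K$-width at most $r$. So each of its finite entries is $K$-linked with some strand, and we fix one such strand as the *index* of the entry.

Along a geodesic, the indices cannot contain a subsequence $j,j',j$ with $j\ne j'$. Otherwise $\rho_j$ and $\rho_{j'}$ would be $3K$-linked, by Lemma 1(2). Hence
$$\text{the index changes at most } r-1 \text{ times along any geodesic.} \tag{3}$$

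For $0\le s\le r+1$, put
$$H_s=B_{i'+s},\qquad \gamma_s=i+4(r+1-s).$$
Call a nonempty interval *$s$-tame* if at least $s$ strands are $H_s$-low on it. This property passes to subintervals. We prove, by downward induction on $s$, that the product over every $s$-tame interval has grade $\gamma_s$. This suffices, since the whole chain is 0-tame and $\gamma_0\le i'$.

No interval is $(r+1)$-tame, so the case $s=r+1$ is vacuous. Let $s\le r$, let $J$ be $s$-tame, and let $\Lambda$ be a set of $s$ strands that are $H_s$-low on $J$.

Cut $J$ greedily into *pieces*, namely shortest intervals that are not $(s+1)$-tame, and a remainder that is $(s+1)$-tame or empty. Group the pieces into *chunks* of $3r$ consecutive pieces. What is left is a *tail*, made of fewer than $3r$ pieces and the remainder.

Every subinterval of a chunk, or of the tail, splits into at most $6r$ parts, each of them $(s+1)$-tame or a single block. By the induction hypothesis and Lemma 6(3), its product has grade $\gamma:=\gamma_{s+1}+1$.

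We apply Lemma 7 to the chain whose blocks are the products of the chunks, with grade $\gamma$, threshold $H=H_s$ and the strands in $\Lambda$. We have $H_s\ge B_{\gamma+1}$. Condition (a) holds because $H_s^{3D}=H_{s+1}\le B_{i''}$. Condition (b) holds by the choice of $\Lambda$. It remains to check (c).

Shift the original blocks to norm 0. Let $Z$ be the product of a chunk, and let $\sigma$ be a geodesic on that chunk of weight at most $\|Z\|+H_s^{2D}$. The chunk consists of $r$ triples of pieces. By (3), $\sigma$ has a constant index $j$ on one of these triples. By Lemma 1(1), $\sigma$ is $K$-linked with $\rho_j$ on the chunk. We show that $\rho_j\in\Lambda$.

Let $I$ be a nonempty subinterval of the middle piece of that triple. Let $I^+$ be $I$ extended by one block on each side. Split the chunk into five parts: the part before $I^+$, a single block, $I$, a single block, and the part after $I^+$. The nonempty parts have grade $\gamma$. By Lemma 6(1), $\|Z\|$ exceeds the sum of their norms by at most $5B_\gamma^D$. On each of the two outer parts, $\sigma$ weighs at least the norm. Therefore
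$$\mathrm{wt}_{I^+}(\sigma)\le\|X_I\|+H_s^{2D}+5B_\gamma^D.$$
By Lemma 1(3),
$$\mathrm{wt}_I(\rho_j)\le\|X_I\|+H_s^{2D}+5B_\gamma^D+2K\le\|X_I\|+H_{s+1}.$$

So $\rho_j$ is $H_{s+1}$-low on the middle piece. The $s$ strands of $\Lambda$ are also $H_{s+1}$-low on it, and a piece is not $(s+1)$-tame. Hence $\rho_j\in\Lambda$, which proves (c). For $s=0$, this argument shows that there are no chunks at all.

If there are chunks, Lemma 7 shows that their product has grade $\gamma+2$. Multiplying by the tail gives grade $\gamma+3=\gamma_s$, by Lemma 6(3). ∎

### 7.3 A Finite Gap is Doubly Exponential

**Lemma 9.** *If $\mathrm{gap}(\mathcal A)<\infty$, then $\mathrm{gap}(\mathcal A)\le B_{i^*+1}\le(W+1)^{2^{O(n^4)}}$.*

*Proof.* We show that the matrix of every nonempty path in the context graph has grade $i^*$. We proceed in rounds $m=0,\dots,n-1$. At the start of round $m$, we have a chain of blocks of grade $i=m(5n+5)$ and of $B_i$-width at most $r=n-m$. For round 0, we take the edges of the path.

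Let $i',i''$ be as in Lemma 8. Cut the chain greedily into shortest intervals whose product has $B_{i''}$-width at most $r-1$, and a remainder.

Removing the last block from one of these intervals leaves either nothing or a product of $B_{i''}$-width at least $r$. In the latter case, that product has grade $i'$ by Lemma 8. By Lemma 6(3), the product over the whole interval has grade $i'+1\le i''$. These products form the chain for the next round. The remainder, if nonempty, has grade $i'$ by Lemma 8, and we set it aside.

No block has width 0, so nothing is passed on after round $n-1$. The matrix of the path is therefore a product of at most $n$ remainders, each of grade $i^*-1$. By Lemma 6(3), it has grade $i^*$.

Applying Lemma 6(1) to two consecutive paths gives $\mathrm{gap}(\mathcal A)\le2B_{i^*}^D\le B_{i^*+1}$. Finally, $B_{i^*+1}=B_0^{(3D)^{i^*+1}}$, where $D=2^{O(n^2)}$ and $i^*=O(n^2)$. ∎

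## 8 Determinization of Min-Plus Automata is in EXPSPACE

**Theorem 1.** *Deciding whether a WFA has a deterministic equivalent is in EXPSPACE. So is deciding whether it has an unambiguous equivalent. In either case, if an equivalent exists, then there is one with at most $(W+1)^{2^{O(n^4)}}$ states.*

*Proof.* Let $C=B_{i^*+1}$, which depends only on $n$ and $W$. Let $b$ and $b'$ be as in Lemma 3. By Lemmas 2, 3 and 9:

- $\mathcal A$ has an unambiguous equivalent if and only if it is equivalent to $\mathcal U_b$;
- $\mathcal A$ has a deterministic equivalent if and only if it is equivalent to $\mathcal D_{b'}$.

Both candidates have at most $(W+1)^{2^{O(n^4)}}$ states.

Each candidate is pointwise at least $\mathcal A$ and has at most one accepting run per word. So equivalence fails exactly when some accepting run of $\mathcal A$ reads a word that the candidate rejects, or is cheaper than the candidate's accepting run on that word.

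The first possibility does not arise for $\mathcal U_b$. For $\mathcal D_{b'}$, it is a reachability question in the product with $\mathcal A$, after adding a rejecting sink. For the second possibility, give the product the weights of $\mathcal A$ minus those of the candidate, and look for a negative accepting path. Such a path exists if and only if there is a simple one, or there is a simple negative cycle that is both reachable and co-reachable.

Each of these witnesses can be guessed on the fly, storing a constant number of product states and counters of exponentially many bits. Savitch's theorem completes the proof. ∎

**Remark 1 (Complexity).** For fixed $n$, the candidates have size polynomial in $W$ and $|\Sigma|$. Both problems can then be solved in time polynomial in $W$ and $|\Sigma|$, by a shortest-path computation. The theorem extends to rational weights by scaling, and to max-plus automata by negating the weights.

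Both problems are PSPACE-hard, by a standard reduction from NFA universality. Given an NFA, construct a WFA that maps $w\#u$ to 0 if the NFA accepts $w$, and to $\min(|u|_a,|u|_b)$ otherwise. If the NFA is universal, this WFA is determinizable. If not, its gap is infinite, as in Example 1, and Lemma 2 applies. We do not know where between PSPACE and EXPSPACE the exact complexity lies.

## References

1. S. Almagor, G. Arbel, S. Sheinvald. Determinization of min-plus weighted automata is decidable. SODA, 2026.
2. S. Almagor, G. Arbel, S. Sheinvald. A complexity bound for determinisation of min-plus weighted automata. arXiv:2602.01221, 2026.
3. S. Almagor, G. Arbel, S. Sheinvald. Unambiguisability and register minimisation of min-plus models. arXiv preprint, 2025.
4. S. Almagor, N. Dafni. Determinization of integral discounted-sum automata is decidable. arXiv:2310.09115, 2023.
5. U. Boker, T. A. Henzinger. Exact and approximate determinization of discounted-sum automata. *Log. Methods Comput. Sci.* 10(1), 2014.
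6. C. Choffrut. Une caractérisation des fonctions séquentielles et des fonctions sous-séquentielles en tant que relations rationnelles. *Theor. Comput. Sci.* 5, 1977.
7. M. Develin, F. Santos, B. Sturmfels. On the rank of a tropical matrix. In *Combinatorial and Computational Geometry*, 2005.
8. E. Filiot, I. Jecker, N. Lhote, G. A. Pérez, J.-F. Raskin. On delay and regret determinization of max-plus automata. LICS, 2017.
9. K. Hashiguchi. Limitedness theorem on finite automata with distance functions. *J. Comput. Syst. Sci.* 24, 1982.
10. D. Kirsten, S. Lombardy. Deciding unambiguity and sequentiality of polynomially ambiguous min-plus automata. STACS, 2009.
11. I. Klimann, S. Lombardy, J. Mairesse, C. Prieur. Deciding unambiguity and sequentiality from a finitely ambiguous max-plus automaton. *Theor. Comput. Sci.* 327, 2004.
12. D. Krob. The equality problem for rational series with multiplicities in the tropical semiring is undecidable. *Int. J. Algebra Comput.* 4, 1994.
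13. H. Leung. On the topological structure of a finitely generated semigroup of matrices. *Semigroup Forum* 37, 1988.
14. S. Lombardy, J. Sakarovitch. Sequential? *Theor. Comput. Sci.* 356, 2006.
15. M. Mohri. Finite-state transducers in language and speech processing. *Comput. Linguist.* 23, 1997.
16. I. Simon. Factorization forests of finite height. *Theor. Comput. Sci.* 72, 1990.
17. I. Simon. On semigroups of matrices over the tropical semiring. *RAIRO Theor. Inform. Appl.* 28, 1994.

## A Proof of Lemma 5

The *pattern* of a matrix over $\mathbb N\cup\{\infty\}$ is obtained by replacing every positive integer by 1. Patterns form a monoid $\mathcal P$ of size $\mu=3^{n^2}$ under the $(\min,\max)$ product, and taking patterns is a morphism.

Let $\mathcal C$ consist of the entrywise limits of products along nonempty paths of $\Gamma$ with fixed end colours. It is closed under limits and under products with matching colours. Covers compose: if $Y$ $N_1$-covers $X$ and $Y'$ $N_2$-covers $X'$, then $YY'$ $(N_1+N_2)$-covers $XX'$.

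*Stabilization.* For an idempotent pattern $e$, define
$$e^\sharp(p,q)=\min\{\max(e(p,c),e(c,q)) : e(c,c)=0\}.$$
Let $Y$ have pattern $e$, and let $Y^\infty$ be any limit point of its powers. We claim that $Y^\infty$ has pattern $e^\sharp$.

Indeed, a sufficiently long run of bounded weight contains a cycle of weight 0. By idempotency, it visits a state $c$ with $e(c,c)=0$. Conversely, a run can wait in such a state for any length of time at no cost. These two observations identify the finite entries of $Y^\infty$. Applied to runs of weight 0, they also identify its zero entries.

Since $e^\sharp\ge e$ entrywise, $Y^\infty$ covers everything that $Y$ covers, with the same bound. The matrices $YY^\infty$, $Y^\infty Y$ and $Y^\infty Y^\infty$ are also limit points of the powers of $Y$. So $e^\sharp$ is idempotent and $ee^\sharp=e^\sharp e=e^\sharp$. In a finite monoid, two idempotents related in this way are equal if they generate the same two-sided ideal. Hence
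$$e^\sharp\ne e\quad\Longrightarrow\quad\mathcal Pe^\sharp\mathcal P\subsetneq\mathcal Pe\mathcal P. \tag{4}$$

*Sequences with no unstable factor.* Consider a sequence of elements of $\mathcal C$ with matching colours, each of which $N_0$-covers a corresponding matrix. Call a factor *unstable* if it starts and ends in the same colour and its product has an idempotent pattern $e\ne e^\sharp$. We claim that if there is no unstable factor, then the product of the sequence is an $N_0S^{9\mu}$-cover of the corresponding product.

We use Simon's theorem [16]. For a morphism into a semigroup of size $\mu$, every nonempty word has a factorization tree of height at most $9\mu$ with the following property: whenever a node has more than two children, all of them map to the same idempotent. It suffices to show that each level of this tree multiplies the covering bound by at most $S$.

This is clear at a node with at most $S$ children. At a node with more children, two boundaries have the same colour, so the common idempotent satisfies $e=e^\sharp$. Thus every finite entry $(p,q)$ has a state $c$ with $e(c,c)=0$ and with $e(p,c)$ and $e(c,q)$ finite. In the covered matrices, go from $p$ to $c$ in the first child, stay in $c$ at cost 0, and go to $q$ in the last child. The bound at most doubles. The condition on zero entries is preserved by all products. This proves the claim.

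*The induction.* Start with the sequence $Y_1,\dots,Y_k$, and repeat the following round. Let $N_0$ be the current covering bound.

Cut the sequence greedily into shortest groups that contain an unstable factor, and a remainder that contains none. Set the remainder aside. In each group, an unstable factor ends at the last element. Replace the product $Y$ of that factor by $Y^\infty$, which belongs to $\mathcal C$ because the factor starts and ends in the same colour. Then multiply out the group.

Apply the claim to the part of the group before that factor, and to the factor without its last element. This shows that the new element is a cover with bound at most $3N_0S^{9\mu}\le N_0S^{9\mu+2}$. The new elements form the sequence for the next round.

By (4), the largest size of an ideal generated by the pattern of an element of the sequence decreases in every round. So the sequence is empty after at most $\mu$ rounds. The product of the at most $\mu$ remainders, in their original order, is an element of $\mathcal C$ from $c_0$ to $c_k$. It covers $X_1\cdots X_k$ with bound at most
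$$\mu\,N S^{(9\mu+2)\mu}\le NS^{12\mu^2}=NS^h. \qquad ∎$$
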